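\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,mathrsfs,enumerate}
\usepackage{hyperref}

\newtheorem{thrm}{Theorem}[section]
\newtheorem{lemma}[thrm]{Lemma}
\newtheorem{remark}[thrm]{Remark}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\E{\mathbb{E}}
\def\P{\mathbb{P}}
\def\1{\mathbf{1}}
\def\dif{{\rm d}}
\def\tr{{\rm tr}\,}
\def\eps{\varepsilon}
\def\sA{\mathscr{A}}
\def\sK{\mathscr{K}}
\def\sL{\mathscr{L}}
\def\cF{\mathcal{F}}
\def\cT{\mathcal{T}}
\def\cD{\mathcal{D}}
\def\mA{\mathsf{A}}
\def\mB{\mathsf{B}}
\def\mS{\mathsf{S}}
\def\mP{\mathsf{P}}

\begin{document}
\allowdisplaybreaks

\title[Krylov--Safonov estimates for nonlocal kinetic operators]{Krylov--Safonov estimates for nonlocal kinetic operators of order close to two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a weak Harnack inequality and interior H\"older estimates for the kinetic operator in non-divergence form
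\[
\partial_tu+v\cdot\nabla_xu+{\rm p.v.}\int_{\R^d}\big(u(t,x,v+h)-u(t,x,v)\big)K(t,x,v,h)\,\dif h .
\]
The kernel is even in $h$, comparable to $|h|^{-d-\alpha}$, and only measurable in $(t,x,v)$. The estimates hold for arbitrary ellipticity constants and every $\alpha\in[\alpha_0,2)$, where $\alpha_0<2$ depends on the dimension alone. No cancellation condition is imposed. The proof is probabilistic. Small jumps make the position absolutely continuous, and three large jumps then reach any open set with a probability controlled by its measure.
\end{abstract}

\maketitle

\section{Introduction}

The regularity theory of nonlinear elliptic and parabolic equations starts from estimates that use no smoothness of the coefficients. For second-order operators there are two such estimates. The theorem of De Giorgi and Nash treats the divergence form ${\rm div}(a\nabla u)$, and the theorem of Krylov and Safonov \cite{KS80} treats the non-divergence form $\tr(a\nabla^2u)$. The first rests on energy inequalities. The second rests on the Aleksandrov--Krylov estimate \cite{Kr76}, which says that a diffusion cannot spend much time in a set of small measure.

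Both theories extend to the nonlocal operators
\[
{\rm p.v.}\int_{\R^d}\big(u(v+h)-u(v)\big)K(v,h)\,\dif h,\qquad K(v,h)\asymp|h|^{-d-\alpha},\quad\alpha\in(0,2).
\]
The symmetry $K(v,h)=K(v+h,-h)$ corresponds to the divergence form, and $K(v,h)=K(v,-h)$ to the non-divergence form. In the second case H\"older estimates were obtained by Bass and Levin \cite{BL02} and extended in \cite{Si06,CS09,CD14,SS16}. For fixed $\alpha$ no Aleksandrov estimate is needed, because a single jump lands in a given set with probability proportional to its measure.

In kinetic equations the diffusion acts only on the velocity $v$, and it reaches the position $x$ through the transport term $v\cdot\nabla_x$. For the divergence form, H\"older estimates were proved in \cite{GIMV19} for second-order operators and by Imbert and Silvestre \cite{IS20} for nonlocal ones. The kinetic Krylov--Safonov theorem was posed as an open problem in \cite{Si22}. Its second-order case was settled in 2026 through a kinetic Aleksandrov estimate \cite{HaZ26,LMMNSZ26}.

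This leaves the nonlocal kinetic equation in non-divergence form, for which neither of the two mechanisms above is available. A jump does not change the position, so one jump cannot reach a general set. Moreover, integral Aleksandrov estimates can fail for even, uniformly elliptic nonlocal kernels \cite{JX26}. We know of no published H\"older estimate for this equation, for any $\alpha<2$, that assumes only measurability and ellipticity.

In this paper we prove such an estimate for all orders in an interval $[\alpha_0(d),2)$. The interval does not depend on the ellipticity constants.

\subsection{Main result}
Fix $d\ge1$, $\alpha\in(1,2)$ and $\lambda,\Lambda>0$. Let $\sA$ be the set of Borel functions $k:\R^d\setminus\{0\}\to[0,\infty)$ such that
\begin{equation}\label{class}
k(h)=k(-h),\qquad k(h)\ge\frac{\lambda}{|h|^{d+\alpha}},\qquad \int_{|h|\le r}|h|^2k(h)\,\dif h\le\Lambda r^{2-\alpha}\quad\forall r>0 .
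\end{equation}
Every even kernel comparable to $|h|^{-d-\alpha}$ satisfies \eqref{class} for some $\lambda,\Lambda$. For $k\in\sA$ put
\[
\sL_ku(t,x,v):=\frac12\int_{\R^d}\big(u(t,x,v+h)+u(t,x,v-h)-2u(t,x,v)\big)k(h)\,\dif h .
\]
Let $K$ be a Borel function with $K(t,x,v,\cdot)\in\sA$ for all $(t,x,v)$, and define
\[
\sK u:=\partial_tu+v\cdot\nabla_xu+\sL_{K(t,x,v,\cdot)}u .
\]
This is the backward form of the equation. The substitution $(t,x)\mapsto(-t,-x)$ gives the forward form. We write $z=(x,v)$ and use the cylinders
\[
Q_r(t_0,z_0):=\big\{0\le t-t_0<r^\alpha,\ |x-x_0-(t-t_0)v_0|<r^{1+\alpha},\ |v-v_0|<r\big\},
\]
together with $Q_r:=Q_r(0,0)$ and
\[
Q_*:=[0,\tfrac14]\times B_1\times B_1,\qquad Q^*:=(\tfrac12,1)\times B_1\times B_1 .
\]

\begin{thrm}\label{thm1}
For every $d\ge1$ there is $\alpha_0=\alpha_0(d)\in(1,2)$ with the following property. Let $\alpha\in[\alpha_0,2)$, let $\lambda,\Lambda>0$ be arbitrary, and let $G\ge0$ be a constant.
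\begin{enumerate}[(i)]
\item {\bf (Weak Harnack inequality):} There are $\eps_0=\eps_0(d)>0$ and $C=C(d,\alpha,\lambda,\Lambda)$ such that every bounded nonnegative $u\in C^2([0,1]\times\R^{2d})$ with $\sK u\le G$ satisfies
\begin{equation}\label{WH}
\Big(\int_{Q^*}u^{\eps_0}\Big)^{1/\eps_0}\le C\Big(\inf_{Q_*}u+G\Big).
\end{equation}
\item {\bf (H\"older estimate):} There are $\beta\in(0,1)$ and $C$, depending only on $d,\alpha,\lambda,\Lambda$, such that every bounded $u\in C^2([0,1)\times B_1\times\R^d)$ with $|\sK u|\le G$ in $Q_1$ satisfies
\begin{equation}\label{Hol}
|u(t,z)-u(t',z')|\le C\big(\|u\|_\infty+G\big)\,|(t,z)-(t',z')|^\beta
\end{equation}
for all $(t,z),(t',z')\in Q_{1/2}$.
\end{enumerate}
\end{thrm}

\begin{remark}\rm
The theorem makes no assertion for $\alpha<\alpha_0$. The proof gives a computable value of $\alpha_0$, which we have not tried to optimize. We do not claim that the constants stay bounded as $\alpha\to2$.
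\end{remark}

\begin{remark}\rm
Let $M^\pm$ be the Pucci operators of the even kernels between two multiples of $|h|^{-d-\alpha}$. Suppose that
\[
(\partial_t+v\cdot\nabla_x+M^-)u\le G,\qquad(\partial_t+v\cdot\nabla_x+M^+)u\ge-G .
\]
Then $|\sK u|\le G$ for a Borel convex combination $K$ of the two extremal kernels. Hence \eqref{Hol} applies to classical solutions of kinetic Bellman and Isaacs equations. By scaling, \eqref{Hol} also shows that bounded $C^2$ solutions of $\sK u=0$ in $[0,\infty)\times\R^{2d}$ are constant.
\end{remark}

The restriction on $\alpha$ comes from an estimate for general martingales. A \emph{kinetic martingale} is an adapted process $Z=(X,V)$ on a filtered probability space such that
\[
\dif X_t=V_t\,\dif t,\qquad \dif V_t=\int_{\R^d}h\,\tilde\mu(\dif t,\dif h).
\]
Here $\mu$ is the jump measure of $V$, its compensator is $\nu_t(\dif h)\dif t$ with $\nu_t$ even, $\tilde\mu:=\mu-\nu_t\,\dif t$, and $\E\int\!\int|h|^2\wedge|h|\,\nu_t(\dif h)\dif t$ is finite on bounded time intervals. For $\ell\in(0,\infty]$ set
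\[
a^\ell_t:=\int_{|h|\le\ell}h\otimes h\,\nu_t(\dif h).
\]
We call $Z$ \emph{normalized} if its time interval is $[0,1]$ and $\E\int_0^1a_t^\infty\dif t\le I$ as matrices. For Borel sets $A,A'\subset\R\times\R^{2d}$ we write $A\prec_\varrho A'$ if $(t,z)\in A$ and $|z'-z|\le\varrho$ imply $(t,z')\in A'$. The proof of the next lemma is given in Section~3.

\begin{lemma}\label{key}
For every $\eps\in(0,1)$ there are $q\ge3$, $c_0\in(0,1)$ and $C$, depending only on $d$ and $\eps$, with the following property. Put $\gamma:=\frac{q-1}{2dq}$. For every normalized kinetic martingale, every $\varrho\in(0,1]$ and all $A\prec_\varrho A'$,
\begin{equation}\label{keyeq}
\E\int_0^1\1_A(t,Z_t)\,\big(\det a_t^{c_0\varrho^4}\big)^\gamma\,\dif t\le C\big(\varrho^{-\eps}|A'|\big)^{1/q}.
\end{equation}
\end{lemma}

\begin{remark}\rm
Lemma \ref{key} assumes no pointwise upper bound on the noise, which is why $\alpha_0$ does not depend on $\Lambda/\lambda$. If $\nu_t(\dif h)\ge\lambda|h|^{-d-\alpha}\dif h$, the determinant in \eqref{keyeq} is at least a constant times $\varrho^{4d(2-\alpha)}$. For $\alpha$ close to $2$, removing it costs only a small power of $\varrho$.
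\end{remark}

\subsection{Related work}
For kernels that do not depend on $(t,x,v)$, Hou and Zhang \cite{HZ24} obtained sharp two-sided bounds for the heat kernel. Kassmann and Weidner \cite{KW24} showed that the full local Harnack inequality fails already for the fractional Laplacian.

For rough kernels, the estimates in \cite{IS20,St19,Lo24} and the upper bounds for the fundamental solution in \cite{AN26} are based on energy inequalities. They require the symmetry $K(v,h)=K(v+h,-h)$, or cancellation conditions that control its defect. Such conditions amount to regularity in $v$. For instance, if $K=\kappa(v)|h|^{-d-\alpha}$, the first cancellation condition of \cite{IS20} essentially asks that $\Delta^{\alpha/2}\kappa$ be bounded. In non-divergence form, the Schauder estimate of \cite{IS21} assumes a H\"older continuous kernel. Theorem \ref{thm1} needs neither assumption.

For second-order kinetic operators, partial results were obtained in \cite{AT19,Zh26}. The general case is in Hao and Zhang \cite{HaZ26} and in the exposition \cite{LMMNSZ26}, which attributes its proof to the AI system Astra. In that proof, concentration of the adjoint solution is paid for by the oscillation of the local averages of the diffusion matrix, summed over all scales. We use the same principle in Lemma \ref{key}. The Aleksandrov exponent in \cite{LMMNSZ26} tends to infinity with the ellipticity ratio. Lemma \ref{key} allows jumps and has an exponent free of that ratio, at the price of the factor $\varrho^{-\eps}$. Its determinant form is modelled on \cite{Kr76}.

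\subsection{Strategy of proof}
We start from the method of \cite{HZ24}, where the jumps are cut at size one. The small jumps produce a smooth density, and the large jumps, placed at independent uniform times, decide where the mass goes. The lower bound there comes from paths with two large jumps, since two jumps at different times can reach any point of phase space. For a measurable kernel the two parts are dependent, and the small jumps no longer give a smooth density. We keep the two roles and justify each of them differently.

First, two large jumps spread a part of the mass evenly over phase space, down to a fixed small scale (Lemma \ref{twojumps}).

Second, below that scale the small jumps keep the law of $(t,X_t)$ close to uniform. We repeat the cut between small and large jumps at every scale, with a threshold adapted to the local covariance. At each scale, either the process is close to a Kolmogorov diffusion by Lindeberg's argument, or the determinant of the covariance decreases on average. This gives Lemma \ref{key}. The loss $\varrho^{-\eps}$ is then absorbed by the velocity averaging effect of \cite{GLPS88}, after freezing the velocity on short time intervals as in \cite{FP10,DR14} (Lemma \ref{average}).

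Third, one more large jump randomizes the velocity, as in \cite{BL02}, and hits the given set (Lemma \ref{hit}). No barrier function or ink-spots covering is needed.

We use It\^o's formula and the compensation formula as in \cite{JS03}. The notation $A\lesssim B$ means $A\le CB$. The constants $C,c>0$ depend on $d,\alpha,\lambda,\Lambda$ in Section~2, and only on $d$ in Section~3. For matrices, $|\cdot|$ is the Hilbert--Schmidt norm and $\|\cdot\|$ is the operator norm.

\section{Proof of Theorem \ref{thm1}}

We begin with three elementary operations on kinetic martingales, which are also used in Section~3.

\smallskip
\emph{Removing large jumps.} Let $\sigma\le\sigma'$ be stopping times such that $|V_t-V_\sigma|\le\rho$ on $[\sigma,\sigma')$. Define, for times both before and after $\sigma$,
\begin{equation}\label{trunc}
V'_t:=V_\sigma+\int_\sigma^{(t\vee\sigma)\wedge\sigma'}\!\!\int_{|h|\le2\rho}h\,\tilde\mu(\dif s,\dif h),\qquad X'_t:=X_\sigma+\int_\sigma^tV'_s\,\dif s .
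\end{equation}
Then $Z'$ is a kinetic martingale for the filtration $(\cF_{t\vee\sigma})$, with intensity $\1_{(\sigma,\sigma']}(t)\1_{\{|h|\le2\rho\}}\nu_t(\dif h)$. No jump in $(\sigma,\sigma')$ exceeds $2\rho$, and the compensator of the larger jumps vanishes because $\nu_t$ is even. Hence $Z'=Z$ on $[\sigma,\sigma')$, and $|V'-V_\sigma|\le3\rho$ at all times.

\smallskip
\emph{Boxes and tubes.} For $T\in(0,1]$, a \emph{$T$-box} is a cell of the grid $T^{3/2}\mathbb Z^d\times T^{1/2}\mathbb Z^d$. Given an initial time $t_0$ and a $T$-box $B$ with center $(x_B,v_B)$, put
\[
\cT_B(\rho):=\big\{0\le t-t_0<T,\ |v-v_B|\le\rho,\ |x-x_B-(t-t_0)v_B|\le T\rho\big\}.
\]
Let $\rho\ge\sqrt{dT}$. A path starting in $B$ at time $t_0$ stays in $\cT_B(2\rho)$ as long as $t<t_0+T$ and $|V_t-V_{t_0}|\le\rho$. Moreover,
\begin{equation}\label{overlap}
\sum_B\1_{\cT_B(\rho)}\le C(d)\,(\rho/\sqrt T)^{2d}.
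\end{equation}

\smallskip
\emph{Rescaling.} For a positive definite matrix $\mS$, the change of variables
\begin{equation}\label{rescale}
t=t_0+T\hat t,\qquad x=x_B+T\hat t\,v_B+T\mS\hat x,\qquad v=v_B+\mS\hat v
\end{equation}
preserves kinetic martingales and divides volumes by $T^{d+1}(\det\mS)^2$. We have
\begin{equation}\label{ahat}
\hat a^\infty=T\,\mS^{-1}a^\infty\mS^{-1},\qquad \hat a^{\ell}\ge T\,\mS^{-1}a^{\ell/\|\mS^{-1}\|}\mS^{-1}.
\end{equation}
If $A\prec_{\varrho\|\mS\|}A'$, then the images of $A\cap\cT_B(\rho)$ and $A'\cap\cT_B(\rho+\varrho\|\mS\|)$ are in the relation $\prec_\varrho$.

\smallskip
We now fix the exponents. Let $q,c_0,\gamma$ be given by Lemma \ref{key} with $\eps=1/600$, and set
\begin{equation}\label{exponents}
\alpha_0:=2-\frac1{1500q},\qquad\eta:=\frac1{600d},\qquad\delta:=\frac1{10q}.
\end{equation}
From now on $\alpha\in[\alpha_0,2)$. A kinetic martingale on a half-line is \emph{admissible} if $\nu_t(\dif h)=k_t(h)\dif h$ with $k_t\in\sA$ for all $t$. Summing \eqref{class} over dyadic annuli gives
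\begin{equation}\label{tail}
\int_{|h|>1}|h|k(h)\,\dif h\lesssim1,\qquad\int_{|h|>R}k(h)\,\dif h\lesssim R^{-\alpha},\qquad k\in\sA .
\end{equation}
Apply Doob's inequality to the jumps of size at most one and \eqref{tail} to the others. For every admissible process, every finite stopping time $\sigma$ and $s\in(0,1]$ we obtain
\begin{equation}\label{moment}
\E\Big[\sup_{r\le s}|V_{\sigma+r}-V_\sigma|\,\Big|\,\cF_\sigma\Big]\lesssim s^{1/2},\qquad
\E\big[|X_{\sigma+s}-X_\sigma-sV_\sigma|\,\big|\,\cF_\sigma\big]\lesssim s^{3/2}.
\end{equation}

The first lemma is a form of the two-jump lower bound of \cite{HZ24} that does not need independence.

\begin{lemma}\label{twojumps}
Let $Z$ be admissible and start from a point $(t_*,z_*)\in Q_*$. For $t_0\in[\frac12,1]$, $z\in[-3,3]^{2d}$ and $w\in(0,1)$,
\[
\P\big(|Z_{t_0}-z|\le w\big)\gtrsim w^{N_0},\qquad N_0:=6d+16 .
\]
\end{lemma}

\begin{proof}
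\textbf{(Step 1).} We first treat one jump. By \eqref{moment} there is $c_1\in(0,\frac1{16}]$ such that, after any stopping time, $V$ moves by at most $w$ during time $c_1w^2$ with conditional probability at least $\frac12$. Let $0<s'\le s\le c_1w^2$ and $H\ge1$. Fix a time $t$ and an $\cF_t$-measurable $v_*$. We claim that on $\{|v_*-V_t|\le H\}$,
\begin{equation}\label{onejump}
\P\Big(\sup_{[t,t+s']}|V-v_*|\le H+3w,\ \sup_{[t+s',t+s]}|V-v_*|\le3w\ \Big|\ \cF_t\Big)\gtrsim\frac{s'w^d}{H^{d+\alpha}} .
\end{equation}
If $|v_*-V_t|\le2w$, it suffices that $V$ moves by at most $w$. Otherwise let $\sigma$ be the first time after $t$ at which $|V-V_t|>w$. A jump into the open ball $B_w(v_*)$ at a time in $(t,\sigma]$ must occur at $\sigma$. By the compensation formula and \eqref{class},
\begin{align*}
\P\big(\sigma\le t+s',\ |V_\sigma-v_*|<w\,\big|\,\cF_t\big)
&\ge\frac{\lambda|B_w|}{(H+2w)^{d+\alpha}}\,\E\big[(\sigma-t)\wedge s'\,\big|\,\cF_t\big]\\
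&\gtrsim s'w^dH^{-d-\alpha}.
\end{align*}
With conditional probability at least $\frac12$, the velocity then stays within $w$ of $V_\sigma$ on $[\sigma,\sigma+s]$. This proves \eqref{onejump}.

\textbf{(Step 2).} Put $s=c_1w^2$, $s'=s^2$ and $t_1=t_0-s-s'>\frac14$. By \eqref{moment}, $|Z_{t_1}|\le C$ with probability at least $\frac12$. On this event, apply \eqref{onejump} at time $t_1$ with $v_*=(x-X_{t_1})/s$ and $H=C/s$. On the resulting event,
\[
|X_{t_1+s}-x|\le s'(H+3w)+3ws\lesssim s,\qquad|V_{t_1+s}-v|\lesssim1/s .
\]
Apply \eqref{onejump} again at time $t_1+s=t_0-s'$, with $v_*=v$, a larger constant in $H$, and both lengths equal to $s'$. Then $|V_{t_0}-v|\le3w$, and $X$ moves by at most $Cs$ during $[t_0-s',t_0]$. Hence $|Z_{t_0}-z|\le Cw$ with probability at least
\[
c\,(s^2w^ds^{d+\alpha})^2\gtrsim w^{N_0}.
\]
Replacing $w$ by $w/C$ completes the proof.
\end{proof}

The next two lemmas concern a short time interval and an evenly spread initial law. For $T\in(0,1]$, an admissible process starting at time $0$ is called \emph{$T$-spread} if
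\[
|V_0|\le\sqrt d,\qquad\P(Z_0\in B)\le T^{2d}\quad\text{for every $T$-box }B .
\]
For such a process put
\[
\rho:=T^{1/2-\eta}\le1,\qquad\zeta:=T\wedge\inf\{t:|V_t-V_0|>\rho\}.
\]
Then $|V_t|\le\sqrt d+1$ for $t<\zeta$, and $\P(\zeta<T)\lesssim T^\eta$ by \eqref{moment}.

\begin{lemma}\label{thin}
Let $Z$ be $T$-spread, $0<r\le T$ and $A\prec_{r^2}A'$. Then
\[
\frac1T\,\E\int_0^\zeta\1_A(t,Z_t)\,\dif t\lesssim\Big(r^{-1/100}\,\frac{|A'|}T\Big)^{1/q}.
\]
\end{lemma}

\begin{proof}
Remove the large jumps as in \eqref{trunc}, with $\sigma=0$ and $\sigma'=\zeta$. The new process has $a_t^\infty\le\Lambda(2\rho)^{2-\alpha}I\le b^2I$, where $b:=1\vee\sqrt{2\Lambda}$. Condition on $\{Z_0\in B\}$ for a $T$-box $B$, and apply \eqref{rescale} with $t_0=0$ and $\mS=b\sqrt T\,I$. By \eqref{ahat}, the result is normalized.

Take $\varrho=r^2/b$ and $\ell=c_0b\sqrt T\varrho^4$, so that $r^9\lesssim\ell\le2\rho$. The lower bound in \eqref{class} gives $a^\ell_t\gtrsim\ell^{2-\alpha}I$. Since $d\gamma\le\frac12$, \eqref{ahat} and \eqref{exponents} show that before $\zeta$
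\[
\big(\det\hat a^{c_0\varrho^4}\big)^\gamma\gtrsim r^{5(2-\alpha)}\ge r^{1/(300q)}.
\]
Also $\varrho^{-\eps}\lesssim r^{-1/300}$ and $\varrho\|\mS\|\le r^2\wedge\rho$. Before $\zeta$ the path lies in $\cT_B(2\sqrt d\rho)$. Lemma \ref{key} therefore yields
\[
\frac1T\,\E\Big[\int_0^\zeta\1_A(t,Z_t)\,\dif t\,\Big|\,Z_0\in B\Big]\lesssim\Big(r^{-2/300}\,T^{-2d-1}\,\big|A'\cap\cT_B(3\sqrt d\rho)\big|\Big)^{1/q}.
\]
Average over $B$ and use Jensen's inequality. By \eqref{overlap},
\[
\sum_B\P(Z_0\in B)\,T^{-2d}\,\big|A'\cap\cT_B(3\sqrt d\rho)\big|\lesssim T^{-2d\eta}|A'|\le r^{-1/300}|A'| ,
\]
and the assertion follows.
\end{proof}

We now pass from phase space to position, where the loss in $r$ becomes a gain. Fix a smooth probability density $\chi$ supported in $B_1$. We write $\psi_r$ for the convolution in $x$ of $\psi(t,x)$ with $r^{-d}\chi(\cdot/r)$.

\begin{lemma}\label{average}
Let $Z$ be $T$-spread, and let $\psi:[0,T]\times\R^d\to[0,1]$ be continuous and vanish for $|x|\ge1$. Then for $0<r\le T^{7/5}$,
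\[
\Big|\frac1T\,\E\int_0^\zeta(\psi-\psi_r)(t,X_t)\,\dif t\Big|\lesssim r^\delta .
\]
\end{lemma}

\begin{proof}
Since $\psi_r\to\psi$ uniformly, by telescoping it suffices to prove the bound with $\phi:=\psi_{r/2}-\psi_r$ in place of $\psi-\psi_r$. Extend $\phi$ by zero for $t\notin[0,T]$. We have $|\phi|\le1$ and $|\nabla_x\phi|\lesssim1/r$. Put $s:=r^{3/4}$ and average $\phi$ along free flights:
\[
\Phi(t,x,v):=\frac1s\int_0^s\phi(t+y,x+yv)\,\dif y .
\]
By \eqref{moment}, replacing $\phi(t+y,X_t+yV_t)$ by $\phi(t+y,X_{t+y})$ costs at most $Cs^{3/2}/r=Cr^{1/8}$ in expectation. Shifting time by $y\le s$ changes $\int_0^\zeta\phi(t,X_t)\dif t$ by at most $2s$, and $s/T\le r^{1/28}$. Hence
\begin{equation}\label{freeze}
\Big|\frac1T\,\E\int_0^\zeta\phi(t,X_t)\,\dif t\Big|\le\frac1T\,\E\int_0^\zeta|\Phi(t,Z_t)|\,\dif t+Cr^{1/28}.
\end{equation}

Let $(\omega,\xi)$ be the Fourier variables of $(t,x)$. Then
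\[
|\widehat\Phi(\omega,\xi,v)|\le\Big(1\wedge\frac2{s|\omega+\xi\cdot v|}\Big)|\widehat\phi(\omega,\xi)|,\qquad|\widehat\phi|^2\lesssim r|\xi|\,|\widehat\psi|^2 .
\]
The square of the factor in parentheses has integral at most $C/(s|\xi|)$ over $\{|v|\le\sqrt d+2\}$. By Plancherel's theorem,
\begin{equation}\label{L2}
\int_{\{|v|\le\sqrt d+2\}}|\Phi|^2\,\dif t\,\dif z\lesssim\frac rs\,\|\psi\|_{L^2}^2\lesssim r^{1/4}T .
\end{equation}
Moreover $|\nabla_z\Phi|\le C_1/r$ for some constant $C_1$. Thus the subsets
\begin{align*}
A&:=\{|\Phi|>(C_1+1)r^{1/16},\ |v|\le\sqrt d+1\},\\
A'&:=\{|\Phi|>r^{1/16},\ |v|\le\sqrt d+2\}
\end{align*}
of $[0,T]\times\R^{2d}$ satisfy $A\prec_{r^2}A'$, and $|A'|\lesssim r^{1/8}T$ by \eqref{L2}. Since $|\Phi|\le1$, Lemma \ref{thin} gives
\[
\frac1T\,\E\int_0^\zeta|\Phi(t,Z_t)|\,\dif t\lesssim r^{1/16}+r^{(1/8-1/100)/q}\lesssim r^\delta .
\]
As $\delta\le1/30$, this and \eqref{freeze} prove the lemma.
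\end{proof}

\begin{remark}\rm
Take $T=1$ and $Z_0=0$. Lemma \ref{average} gives $\E\int_0^\zeta\psi(t,X_t)\dif t\lesssim r^\delta+r^{-d}\|\psi\|_{L^1}$ for all $r\le1$. Hence the occupation measure of $(t,X_t)_{t<\zeta}$ gives mass at most $C|A|^{\delta/(d+\delta)}$ to every Borel set $A$. It therefore has a density in $L^{p_0}$, for some $p_0>1$ depending only on $d$. This is an Aleksandrov estimate for sources that do not depend on $v$.
\end{remark}

We can now estimate hitting probabilities. For an open set $O$ let $\sigma_O:=\inf\{t:(t,Z_t)\in O\}$.

\begin{lemma}\label{hit}
There is $N=N(d)$ such that, for every admissible process starting from a point of $Q_*$ and every open $O\subset Q^*$,
\[
\P(\sigma_O<1)\gtrsim|O|^N .
\]
\end{lemma}

\begin{proof}
\textbf{(Step 1).} Let $\psi:[\frac12,1]\times\R^d\to[0,1]$ be continuous and vanish for $|x|\ge1$. We show that
\begin{equation}\label{occup}
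\E\int_{1/2}^1\psi(t,X_t)\1_{\{|V_t|\le\sqrt d+1\}}\,\dif t\gtrsim\|\psi\|_{L^1}^N .
\end{equation}
Let $T=n^{-2}$ with $n$ even, and let $t_0=\frac12+jT$ with $0\le j<n^2/2$. The set $\Pi:=[-3,3)^d\times[-1,1)^d$ is the union of $n_\Pi=12^dT^{-2d}$ $T$-boxes. By Lemma \ref{twojumps}, each of them satisfies
\[
p_B:=\P(Z_{t_0}\in B)\ge p_*:=cT^{3N_0/2}.
\]
Define a probability measure by
\[
\dif\tilde\P:=\frac1{n_\Pi}\sum_{B\subset\Pi}\frac{\1_{\{Z_{t_0}\in B\}}}{p_B}\,\dif\P .
\]
Then $\P\ge p_*\tilde\P$, and all boxes in $\Pi$ have the same $\tilde\P$-probability. The density is $\cF_{t_0}$-measurable, so $(Z_{t_0+t})_{t\ge0}$ is admissible and $T$-spread under $\tilde\P$.

Take $r=T^{7/5}$ and $t\le T$. The function $\psi_r$ is $C/r$-Lipschitz in $x$ and vanishes for $|x|\ge2$. On each box, $x+tv$ varies by at most $CT^{3/2}$. Together with \eqref{moment}, this gives
\begin{align*}
\tilde\E\,\psi_r(t_0+t,X_{t_0+t})&\ge\frac1{|\Pi|}\int_\Pi\psi_r(t_0+t,x+tv)\,\dif x\,\dif v-CT^{1/10}\\
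&=6^{-d}\int_{\R^d}\psi(t_0+t,x)\,\dif x-CT^{1/10}.
\end{align*}
Let $\zeta$ be the stopping time of the shifted process and put $\delta':=\delta\wedge\eta$. By Lemma \ref{average} and $\tilde\P(\zeta<T)\lesssim T^\eta$,
\[
\tilde\E\int_{t_0}^{t_0+\zeta}\psi(t,X_t)\,\dif t\ge6^{-d}\int_{t_0}^{t_0+T}\!\!\int_{\R^d}\psi\,\dif x\,\dif t-CT^{1+\delta'}.
\]
Summing over $j$, we see that the left side of \eqref{occup} is at least
\[
p_*\big(6^{-d}\|\psi\|_{L^1}-CT^{\delta'}\big).
\]
Choose $T$ with $T^{\delta'}$ comparable to a small multiple of $\|\psi\|_{L^1}$. This proves \eqref{occup} with $N=1+3N_0/(2\delta')$.

\textbf{(Step 2).} Let $O_{t,x}:=\{v:(t,x,v)\in O\}$. The function $|O_{t,x}|/|B_1|$ is lower semicontinuous. Hence it has a continuous minorant $\psi\ge0$ with $\|\psi\|_{L^1}\ge|O|/(2|B_1|)$. Up to and including time $\sigma_O\wedge1$, at most one jump lands in $O$, and none does unless $\sigma_O<1$. The compensation formula and \eqref{class} give
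\begin{align*}
\P(\sigma_O<1)&\ge\E\int_{1/2}^1\1_{\{t<\sigma_O\}}\int_{\R^d}\1_O(t,X_t,V_t+h)\,k_t(h)\,\dif h\,\dif t\\
&\ge c\,\E\int_{1/2}^1\1_{\{t<\sigma_O\}}\,\psi(t,X_t)\1_{\{|V_t|\le\sqrt d+1\}}\,\dif t\\
&\ge c\,\E\int_{1/2}^1\psi(t,X_t)\1_{\{|V_t|\le\sqrt d+1\}}\,\dif t-c\,\P(\sigma_O<1).
\end{align*}
The assertion now follows from \eqref{occup}.
\end{proof}

The following lemma transfers this estimate to supersolutions. We freeze the kernel on short time intervals, so no martingale problem with measurable coefficients has to be solved.

\begin{lemma}\label{growth}
Let $R_0\ge2$ and $b,G\ge0$. Let $u$ be bounded and of class $C^2$ on $[0,1]\times\bar B_{R_0+1}\times\R^d$, with $u\ge-b|v|$ there. Suppose that $\sK u\le G$ on $D:=[0,1]\times\bar B_{R_0+1}\times\bar B_{R_0}$. Then for every $m>0$,
\[
\inf_{Q_*}u+G\ge m\Big(c\,\big|\{u>m\}\cap Q^*\big|^N-\frac C{R_0}\Big)-Cb .
\]
\end{lemma}

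\begin{proof}
Fix $(t_*,z_*)\in Q_*$ and $n\ge1$, and put $t_j=t_*+j/n$. Let $\tilde{\mathcal N}$ be a compensated Poisson random measure on $\R_+\times\R^d\times\R_+$ with Lebesgue intensity. Starting from $Z_{t_*}=z_*$, define $Z$ successively on the intervals $(t_j,t_{j+1}]$ by $\dif X_t=V_t\dif t$ and
\[
\dif V_t=\int_{\R^d\times\R_+}h\,\1_{\{y\le k_t(h)\}}\,\tilde{\mathcal N}(\dif t,\dif h,\dif y),\qquad k_t:=K(t_j,Z_{t_j},\cdot).
\]
This process is admissible. Let $O=\{u>m\}\cap Q^*$ and $\sigma=1\wedge\sigma_O\wedge\inf\{t:|V_t|>R_0\}$. Before $\sigma$, the point $(t,Z_t)$ stays in $D$.

The functions $(\partial_t+v\cdot\nabla_x+\sL_k)u$, $k\in\sA$, are uniformly bounded and equicontinuous on $D$. Indeed, by \eqref{tail} the part $|h|>R$ of $\sL_ku$ is $O(\|u\|_\infty R^{-\alpha})$. For $|h|\le R$, the second differences of $u$ divided by $|h|^2$ are bounded and equicontinuous on $D$, and \eqref{class} applies. By \eqref{moment} we can therefore compare the value at $(t,Z_t)$ with the value at $(t_j,Z_{t_j})$, which is at most $G$. It\^o's formula gives
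\[
\E\,u(\sigma,Z_\sigma)\le u(t_*,z_*)+G+o(1)\qquad(n\to\infty).
\]
On $\{\sigma=\sigma_O\}$ we have $u(\sigma,Z_\sigma)\ge m$, and in all cases $u(\sigma,Z_\sigma)\ge-b|V_\sigma|$. By \eqref{moment}, $\E\sup_{t\le1}|V_t|\le C$. Hence
\[
\E\,u(\sigma,Z_\sigma)\ge m\big(\P(\sigma_O<1)-C/R_0\big)-Cb .
\]
Apply Lemma \ref{hit} and let $n\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
{\bf (Weak Harnack inequality).} Take $b=0$ in Lemma \ref{growth} and let $R_0\to\infty$. For all $m>0$ we get
\[
\big|\{u>m\}\cap Q^*\big|\lesssim\Big(\frac{\inf_{Q_*}u+G}m\Big)^{1/N}.
\]
This implies \eqref{WH} with $\eps_0=1/(2N)$.

{\bf (H\"older estimate).} We first show that there are $R\ge4$ and $c_*\in(0,1)$ with the following property. Let $u$ be bounded and $C^2$ on $[0,R^\alpha)\times B_{R^{1+\alpha}}\times\R^d$, and suppose that
\begin{equation}\label{hyp}
|\sK u|\le c_*\ \text{ and }\ 0\le u\le1\ \text{ in }Q_R,\qquad|u|\le2|v|^{1/2}\ \text{ for }|v|\ge R .
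\end{equation}
Then ${\rm osc}_{Q_{1/4}}u\le1-c_*$.

One of the functions $u$ and $1-u$ exceeds $\frac13$ on at least half of $Q^*$. Call it $\tilde u$. It satisfies $\tilde u\ge-2R^{-1/2}|v|$. Lemma \ref{growth} with $R_0=R/2$ gives
\[
\inf_{Q_*}\tilde u+c_*\ge c_2-CR^{-1/2},
\]
where $c_2\in(0,1)$ does not depend on $R$. Choose $R$ so that the right side is at least $c_2/2$, and put $c_*=c_2/4$. Then $\tilde u\ge c_*$ on $Q_{1/4}\subset Q_*$, which proves the property.

Now let $u$ be as in (ii). After dividing by a constant we may assume $\|u\|_\infty\le\frac12$ and $G\le c_*$. Put $\vartheta=1/(4R)$ and $r_j=\vartheta^j/4$, and choose $\beta_1\in(0,\frac12]$ with $\vartheta^{\beta_1}\ge1-c_*$. Fix $(t_0,z_0)\in Q_{1/2}$ and write $Q^j=Q_{r_j}(t_0,z_0)$, so that $Q^0\subset Q_1$. We prove by induction that
\begin{equation}\label{osc}
{\rm osc}_{Q^j}\,u\le\vartheta^{j\beta_1},\qquad j\ge0 .
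\end{equation}
This is clear for $j=0$. Assume it for $j\le n$. With $r=r_n/R$, set
\[
\bar u(t,x,v):=\vartheta^{-n\beta_1}\Big(u\big(t_0+r^\alpha t,\ x_0+r^\alpha tv_0+r^{1+\alpha}x,\ v_0+rv\big)-\inf_{Q^n}u\Big).
\]
The class $\sA$ is invariant under $k\mapsto r^{d+\alpha}k(r\,\cdot)$, and $r^\alpha\vartheta^{-n\beta_1}\le1$. So $\bar u$ satisfies the first two conditions in \eqref{hyp} for a rescaled kernel.

If $|v|\ge R$, let $i\ge1$ be the least integer with $|v|<R\vartheta^{-i}$. Then $\vartheta^{-i}\le4|v|$. Use \eqref{osc} with $j=n-i$ if $i\le n$, and $\|u\|_\infty\le\frac12$ otherwise. In both cases $|\bar u|\le\vartheta^{-i\beta_1}\le2|v|^{1/2}$. Thus \eqref{hyp} holds, and ${\rm osc}_{Q_{1/4}}\bar u\le1-c_*\le\vartheta^{\beta_1}$. This is \eqref{osc} for $j=n+1$.

Finally, let two points of $Q_{1/2}$ be at a small Euclidean distance $s$. The later one lies in the cylinder of radius $(2s)^{1/3}$ based at the earlier one. Hence \eqref{osc} yields \eqref{Hol} with $\beta=\beta_1/3$.
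\end{proof}

\section{Proof of Lemma \ref{key}}

\begin{proof}
Let $1/\tau$ be an integer, large in terms of $d$ and $\eps$. Set
\[
L:=\log\frac1\tau,\qquad\kappa:=L^2,\qquad\theta:=\kappa^{-2},\qquad\rho:=\kappa\sqrt\tau,
\]
and
\[
p:=1+\theta,\qquad q:=p/\theta .
\]
Then $p$ and $q$ are conjugate, and $\gamma p=1/(2d)$. The constants below do not depend on $\tau$. In Steps 1--4 we fix a normalized kinetic martingale $Z$ and pass from time scale $1$ to time scale $\tau$. Step 5 iterates the resulting estimate.

\textbf{(Step 1).} We cut the path into pieces and sort them by their starting points. For $0\le j<1/\tau$, let $\sigma_{j,0}=j\tau$ and
\[
\sigma_{j,i+1}:=(j+1)\tau\wedge\inf\{t>\sigma_{j,i}:|V_t-V_{\sigma_{j,i}}|>\rho\}.
\]
The nonempty intervals $[\sigma_{j,i},\sigma_{j,i+1})$ are called \emph{pieces}, and they partition $[0,1)$. For each piece let $Z^{j,i}$ be the process \eqref{trunc} with $\sigma=\sigma_{j,i}$ and $\sigma'=\sigma_{j,i+1}$, considered on $[j\tau,(j+1)\tau]$. The \emph{label} of the piece is $\iota=(j,B)$, where $B$ is the $\tau$-box containing $Z^{j,i}_{j\tau}$. We write $\cT_\iota$ for the tubes of $B$ with $t_0=j\tau$ and $T=\tau$. During a piece with label $\iota$, the point $(t,Z_t)$ lies in $\cT_\iota(2\rho)$.

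For $\iota=(j,B)$, let $\Omega_{\iota,i}\in\cF_{\sigma_{j,i}}$ be the event that the piece $(j,i)$ is nonempty and has label $\iota$. Define
\[
m_\iota:=\tau\sum_i\P(\Omega_{\iota,i}),\qquad s_\iota:=\sum_i\E\big[\sigma_{j,i+1}-\sigma_{j,i};\,\Omega_{\iota,i}\big].
\]
We discard the labels with $m_\iota=0$, and for the others we put
\[
\mA_\iota:=\frac1{m_\iota}\sum_i\E\Big[\int_{\sigma_{j,i}}^{\sigma_{j,i+1}}a_t^{2\rho}\,\dif t;\,\Omega_{\iota,i}\Big],\qquad\mB_\iota:=\mA_\iota+\theta I .
\]
A piece with $i\ge1$ follows a piece over which $V$ has moved by at least $\rho$. Since $\E|V_1-V_0|^2\le d$, the expected number of such pieces is at most $d/\rho^2$. Therefore
\begin{equation}\label{mass}
s_\iota\le m_\iota,\qquad\sum_\iota s_\iota=1,\qquad\sum_\iota m_\iota\le1+d\theta\le2 .
\end{equation}
Since $V^{j,i}$ moves by at most $3\rho$, It\^o's isometry gives $\tr\mA_\iota\le9\kappa^2$. Hence
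\begin{equation}\label{Bbounds}
\kappa^{-2}I\le\mB_\iota\le16\kappa^2I .
\end{equation}

\textbf{(Step 2).} The following quantity measures how far $Z$ is from a diffusion with covariance $I$:
\[
\cD:=\sum_\iota m_\iota\big|\sqrt{\mB_\iota}-I\big|^2+\E\int_0^1\tr\big(a_t^\infty-a_t^{2\rho}\big)\,\dif t .
\]
By normalization,
\[
\sum_\iota m_\iota\tr\mA_\iota+\E\int_0^1\tr(a_t^\infty-a_t^{2\rho})\,\dif t\le d .
\]
In particular $\cD\lesssim1$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{CS}
\sum_\iota m_\iota\big|\sqrt{\mB_\iota}-I\big|+\sum_\iota m_\iota|\mB_\iota-I|\lesssim\sqrt\cD .
\end{equation}
For a positive semidefinite matrix $\mB$, the arithmetic-geometric mean inequality gives
\begin{equation}\label{AMGM}
(\det\mB)^{1/(2d)}\le\frac1d\,\tr\sqrt\mB=\frac12+\frac{\tr\mB}{2d}-\frac{|\sqrt\mB-I|^2}{2d}.
\end{equation}
Summing this with the weights $m_\iota$ and using \eqref{mass}, we obtain
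\begin{equation}\label{drop}
\sum_\iota m_\iota(\det\mB_\iota)^{1/(2d)}\le1+C\theta-\frac{\cD}{2d}.
\end{equation}

\textbf{(Step 3).} Put $f_\iota:=m_\iota\tau^{-2d-1}$, and call $\iota$ \emph{heavy} if $f_\iota>\kappa^{10d+1}$. In this step we prove
\begin{equation}\label{heavy}
\sum_{\iota\text{ heavy}}m_\iota\lesssim\kappa^{-1}+L\sqrt\cD .
\end{equation}
Let $W$ be a standard Brownian motion in $\R^d$, and let
\[
\mP_sg(x,v):=\E\,g\Big(x+sv+\int_0^sW_r\,\dif r,\ v+W_s\Big)
\]
be the semigroup generated by $v\cdot\nabla_x+\frac12\Delta_v$. Its kernel is Gaussian, and scaling gives
\begin{equation}\label{Kolm}
\|\mP_sg\|_\infty\lesssim s^{-2d}\|g\|_{L^1},\qquad\|\nabla_x^i\nabla_v^l\mP_sg\|_\infty\lesssim s^{-(3i+l)/2}\|g\|_\infty\quad(i+l\le4).
\end{equation}

Set $\tau_1:=\kappa^4\tau\le1$. For $t\in[j\tau,(j+1)\tau)$, let $F_t$ be the union, over the heavy labels $(j,B)$, of the sets
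\[
\big\{(x,v):\ |v-v_B|\le C_1\tau_1^{1/2},\ \ |x-x_B-(t-j\tau+\tau_1)v_B|\le C_1\tau_1^{3/2}\big\}.
\]
Since $\rho=\tau_1^{1/2}/\kappa$, we can choose $C_1=C_1(d)$ so that
\begin{equation}\label{half}
\mP_{\tau_1}\1_{F_t}(z)\ge\tfrac12\qquad\text{for }(t,z)\in\cT_\iota(2\rho),\ \iota\text{ heavy}.
\end{equation}
By \eqref{mass} there are at most $2\kappa^{-10d-1}\tau^{-2d-1}$ heavy labels. Thus $\int_0^1|F_t|\dif t\lesssim\kappa^{-2d-1}$.

Define
\[
U(t,z):=\int_t^1\mP_{s-t+\tau_1}\1_{F_s}(z)\,\dif s,\qquad Y:=\partial_t+v\cdot\nabla_x .
\]
The function $U$ is bounded, smooth in $z$, and continuous and piecewise $C^1$ in $t$. It satisfies
\[
YU+\tfrac12\Delta_vU=-\mP_{\tau_1}\1_{F_t},\qquad U(1,\cdot)=0 .
\]
Splitting the integral at $s=1/\kappa$ and using \eqref{Kolm}, we find
\begin{equation}\label{U0}
U(0,\cdot)\lesssim\kappa^{-1}+\kappa^{2d}\int_0^1|F_s|\,\dif s\lesssim\kappa^{-1}.
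\end{equation}
Let $H:=\nabla_v^2U$. Again by \eqref{Kolm},
\[
|H|\lesssim L,\qquad|\nabla_vH|\lesssim\tau_1^{-1/2},\qquad|\nabla_xH|\lesssim\tau_1^{-3/2},\qquad|YH|\lesssim\tau_1^{-1}.
\]
For the last bound we used the equation and $|YH|\le|\nabla_v^2YU|+2|\nabla_x\nabla_vU|$. Let $H_\iota:=H(j\tau,x_B,v_B)$. Moving first along the axis of the tube and then across it, we get
\begin{equation}\label{Hosc}
|H-H_\iota|\lesssim\tau\tau_1^{-1}+\rho\,\tau_1^{-1/2}+\tau\rho\,\tau_1^{-3/2}\lesssim\kappa^{-1}\qquad\text{on }\cT_\iota(2\rho).
\end{equation}

Let $J_t:=\int\big(U(t,X_t,V_t+h)-U(t,Z_t)-h\cdot\nabla_vU(t,Z_t)\big)\nu_t(\dif h)$. By \eqref{half} and It\^o's formula,
\begin{equation}\label{Ito}
\frac12\sum_{\iota\text{ heavy}}s_\iota\le\E\int_0^1\mP_{\tau_1}\1_{F_t}(Z_t)\,\dif t=\E\,U(0,Z_0)+\E\int_0^1\Big(J_t-\frac12\Delta_vU(t,Z_t)\Big)\dif t .
\end{equation}
Expand $U$ to third order for $|h|\le2\rho$, and to second order for $|h|>2\rho$. This gives
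\[
\Big|J_t-\frac12\,a_t^{2\rho}:H(t,Z_t)\Big|\lesssim\kappa^{-1}\tr a_t^{2\rho}+L\,\tr\big(a_t^\infty-a_t^{2\rho}\big).
\]
On each piece we replace $H(t,Z_t)$ by $H_\iota$, using \eqref{Hosc}. The last term in \eqref{Ito} is then at most
\[
\frac12\sum_\iota H_\iota:(m_\iota\mA_\iota-s_\iota I)+C\kappa^{-1}+CL\cD .
\]
By \eqref{mass} and \eqref{CS}, $\sum_\iota|m_\iota\mA_\iota-s_\iota I|\lesssim\sqrt\cD+\theta$. We also have $L\theta\le\kappa^{-1}$, $\cD\lesssim\sqrt\cD$ and $\sum_\iota(m_\iota-s_\iota)\le d\theta$. Combining these bounds with \eqref{U0} and \eqref{Ito} proves \eqref{heavy}.

\textbf{(Step 4).} We now show that the gain in \eqref{drop} pays for the heavy labels:
\begin{equation}\label{onestep}
\Sigma:=\sum_\iota m_\iota f_\iota^\theta(\det\mB_\iota)^{1/(2d)}\le\kappa^{(10d+2)\theta}.
\end{equation}
Since $f_\iota\le2\tau^{-2d-1}$ and $\theta L\le1$,
\[
f_\iota^\theta\le\kappa^{(10d+1)\theta}\big(1+C\theta L\,\1_{\{\iota\text{ heavy}\}}\big).
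\]
By \eqref{AMGM}, $(\det\mB_\iota)^{1/(2d)}\le1+|\sqrt{\mB_\iota}-I|$. Hence \eqref{CS}, \eqref{drop} and \eqref{heavy} give
\begin{align*}
\kappa^{-(10d+1)\theta}\,\Sigma&\le1+C\theta-\frac{\cD}{2d}+C\theta L\big(\kappa^{-1}+L\sqrt\cD\big)\\
&\le1+C\theta+C\theta^2L^4\le1+C'\theta .
\end{align*}
Here we maximized over $\cD$ and used $\theta=L^{-4}$. For large $L$ we have $1+C'\theta\le\kappa^\theta$, and \eqref{onestep} follows.

\textbf{(Step 5).} For $n\ge0$, let $M_n$ be the least constant such that
\begin{equation}\label{Mn}
\E\int_0^1\1_A(t,Z_t)\big(\det a_t^{\tau^n}\big)^\gamma\,\dif t\le\big(M_n|A'|\big)^{1/q}
\end{equation}
for all normalized kinetic martingales and all $A\prec_{\tau^{n/4}}A'$.

Let $n=0$. If the section of $A$ at time $t$ is nonempty, then the section of $A'$ contains a unit ball. Such times form a set of measure at most $C|A'|$. By \eqref{AMGM}, $\E\int_0^1(\det a_t^\infty)^{\gamma p}\dif t\le1$. H\"older's inequality therefore gives $M_0\lesssim1$.

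Let $n\ge1$ and fix a label $\iota=(j,B)$. Consider the disjoint union of the events $\Omega_{\iota,i}$, $i\ge0$, with the probability measure $(\tau/m_\iota)\sum_i\P|_{\Omega_{\iota,i}}$. On the $i$-th copy use the filtration $(\cF_{t\vee\sigma_{j,i}})$ and the process $Z^{j,i}$. This defines a kinetic martingale on $[j\tau,(j+1)\tau]$. Rescale it by \eqref{rescale}, with $t_0=j\tau$, $T=\tau$ and $\mS=(\tau\mB_\iota)^{1/2}$. By \eqref{ahat}, the expectation of $\int_0^1\hat a^\infty\dif\hat t$ equals $\mB_\iota^{-1/2}\mA_\iota\mB_\iota^{-1/2}\le I$. So the rescaled process is normalized.

For large $L$, \eqref{Bbounds} gives
\[
\|\mS\|\le4\rho\le\tau^{1/4},\qquad\|\mS^{-1}\|\le\kappa\tau^{-1/2}\le\tau^{-1}.
\]
The first bound shows that the images of $A\cap\cT_\iota(2\rho)$ and $A'\cap\cT_\iota(6\rho)$ are in the relation $\prec_{\tau^{(n-1)/4}}$. The second image has volume at most $\kappa^{2d}\tau^{-2d-1}|A'\cap\cT_\iota(6\rho)|$. Since $\tau^n\le2\rho$, no jump of size at most $\tau^n$ has been removed. The second bound and \eqref{ahat} thus show that, during the piece,
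\[
\det a^{\tau^n}\le\det\mB_\iota\cdot\det\hat a^{\tau^{n-1}}.
\]

Apply \eqref{Mn} with $n-1$ to each label and sum. The left side of \eqref{Mn} is at most
\[
\sum_\iota m_\iota(\det\mB_\iota)^\gamma\Big(M_{n-1}\,\kappa^{2d}\tau^{-2d-1}\big|A'\cap\cT_\iota(6\rho)\big|\Big)^{1/q}.
\]
By H\"older's inequality, $p/q=\theta$ and \eqref{overlap}, this is at most
\[
\Sigma^{1/p}\big(C\kappa^{4d}M_{n-1}|A'|\big)^{1/q}.
\]
By \eqref{onestep}, $\Sigma^{1/p}\le\kappa^{(10d+2)/q}$. Since $\kappa=\log^2(1/\tau)$, we can fix $\tau=\tau(d,\eps)$ so small that
\[
M_n\le C\kappa^{14d+2}M_{n-1}\le\tau^{-\eps/4}M_{n-1}.
\]
Consequently $M_n\lesssim\tau^{-\eps n/4}$.

Given $\varrho\in(0,1]$, take the least $n\ge0$ with $\tau^{n/4}\le\varrho$. Then $\tau^n\ge\tau\varrho^4$ and $M_n\lesssim\tau^{-1}\varrho^{-\eps}$. Hence \eqref{Mn} implies \eqref{keyeq} with $c_0=\tau$.
\end{proof}

\end{document}
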